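\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\ev}{\operatorname{ev}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\title{Zig-zag over Unramified Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $K$ be the unramified extension of $\Q_p$ of degree $f$. We give a formula for the reductions of two-dimensional crystalline representations of $G_K$ in terms of $f$ explicit zig-zag curves. There is no upper bound on the weights or on the slopes; instead, one integer at each embedding must lie in a set of density more than $1-10/p$. We also prove an analogue over $K$ of the Breuil--Buzzard--Emerton conjecture, for weights up to $p^{\lfloor p/50\rfloor}$ and slopes inside the analogue of Gouv\^ea's range. If no signed sum of partial slopes is an integer, then the reduction is induced, and its restriction to inertia depends only on the weights and the slopes.
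\end{abstract}

\section{Introduction}

Let $p$ be an odd prime and let $v$ be the valuation with $v(p)=1$. A great deal of work has gone into computing the reductions of the crystalline representations $V_{k,a_p}$ of $G_{\Q_p}$. Explicit answers are available when the slope $v(a_p)$ is large compared with the weight \cite{BLZ}, \cite{BL}, and in many cases when it is less than $p-1$; see \cite{BGR}, \cite{Ars}, \cite{GM}, \cite{BGV} and the references there. For exceptional weights and half-integral slopes up to $\frac{p-1}{2}$, Ghate \cite{Gha} showed, in families, that irreducible and reducible reductions alternate in a zig-zag. Breuil, Buzzard and Emerton conjectured that in even weight a reducible reduction forces an integral slope. Liu--Truong--Xiao--Zhao \cite{LTXZ} proved this for very generic reductions; see also \cite{Wan}.

The same problem over $K=\Q_{p^f}$ arises for Hilbert modular forms. Here the literature we know covers small weights \cite{FL}, \cite{Guz2} and neighborhoods of induced or split representations \cite{Dou}, \cite{Guz1}. Ghate--Pandey \cite{GP} study slopes in $(0,1)$ on the automorphic side, and raise the question of a Hilbert modular version of zig-zag. In this paper we describe a zig-zag pattern which holds for every $f$, in unbounded weight and slope.

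Let $K'$ be the unramified quadratic extension of $K$. The coefficient field $E$ is finite over $\Q_p$ and will be enlarged without comment. Number the embeddings $\tau_i:K'\to E$ so that $\tau_i\circ\mathrm{Frob}=\tau_{i-1}$. Let $\omega_{2f}$ be the fundamental character of level $2f$ attached to $\tau_0$. For a sequence of integers $j=(j_i)$ of period $2f$, put
\[
\chi_j=\omega_{2f}^{\,j_1p^{2f-1}+j_2p^{2f-2}+\cdots+j_{2f}}.
\]
Fix weights $h_i\ge1$ for $i\in\Z/f$. Throughout, $V$ is a crystalline representation of $G_K$ for which $D_{\mathrm{cris}}(V^*)=\bigoplus_i\mathbf D_i$ has the form
\[
\mathbf D_i=Ee_{i,1}\oplus Ee_{i,2},\qquad \varphi(e_{i-1,c})=\alpha_{i,c}\,e_{i,c},\qquad \mathrm{Fil}^{h_i}\mathbf D_i=E(e_{i,1}+e_{i,2}),
\]
with jumps $0$ and $h_i$. Up to twist, this includes every two-dimensional crystalline representation of regular weight for which $\varphi^f$ has distinct eigenvalues and no Hodge line is an eigenline. We write $\bar V$ for the semi-simplified reduction, and we call the numbers
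\[
\gamma_i=v(\alpha_{i,2}/\alpha_{i,1})
\]
the \emph{partial slopes}. For $V_{k,a_p}$ with $v(a_p)<\frac{k-1}{2}$, one has $h=k-1$ and $\gamma=h-2v(a_p)$.

We now define the zig-zag $\cZ(h,n)$ attached to positive integers $h$ and $n$. For an integer $b$, put
\[
A=\Big\lfloor\frac{h+n-b}{2}\Big\rfloor,\qquad B=h-1-A,\qquad C=\Big\lfloor\frac{n+b-h}{2}\Big\rfloor,\qquad D=C+h,
\]
and let $\epsilon\in\{0,1\}$ have the parity of $h+n+b$. If $A,B\ge0$ and $C\ge1$, the $b$-th \emph{vertex} is the point
\begin{equation}\label{vertex}
(s,t)=\left(b+v\Big(\frac{B!\,C!\,D!}{A!\,b!^2}\Big),\ \ n+\epsilon+v\Big(\frac{B!\,n!^2}{A!\,C!\,D!}\Big)\right).
\end{equation}
It is a \emph{valley} if $\epsilon=0$ and a \emph{peak} if $\epsilon=1$. The $b$-th \emph{edge} joins the vertices $b$ and $b+1$. It is \emph{rising} if it starts at a valley and \emph{falling} otherwise. Taking $A,B,C,D$ at its valley end, we give it the labels
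\[
(j^{(1)},j^{(2)})=(A,\,B+1)\ \text{ if it is rising},\qquad (j^{(1)},j^{(2)})=(D,\,-C)\ \text{ if it is falling}.
\]
By \eqref{vertex}, the edge has gradient $+1$ or $-1$ respectively, and horizontal length $1+v(j^{(1)}j^{(2)})$.

We use the following terms.
\begin{itemize}
\item An integer $b$ is \emph{good} if $|b-l|\ge3v(l)+2$ for every positive multiple $l$ of $p$. For $p\ge11$, the good integers have density more than $1-10/p$.
\item An \emph{orbit} for $V$ consists of integers $b_i$ and rational points $P_i=(s_i,t_i)$, for $i\in\Z/f$. The point $P_i$ lies on the $b_i$-th edge of $\cZ(h_i,n_i)$, where $n_i=\lfloor b_{i+1}/p\rfloor$, and we require
\[
\gamma_i=s_i-t_{i-1}\quad\text{for all }i.
\]
\item A \emph{strand} of the orbit is a sequence $c_i\in\{1,2\}$, for $i\in\Z$, such that $c_i\ne c_{i-1}$ exactly when the edge $b_i$ is falling. We also require $c_i=1$ when $P_i$ is a valley, and $c_i=2$ when $P_i$ is a peak.
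\end{itemize}
If no $P_i$ is a vertex, there are two strands. At a vertex lying on two edges one may use either edge, and exactly one set of such choices admits a strand.

\begin{theorem}\label{zigzag}
Let $p\ge11$, and let $f$ and the $h_i$ be arbitrary. Suppose that $V$ has an orbit in which all $b_i$ are good, with a strand $(c_i)$. Let $j_i$ be the label $j^{(c_i)}$ of the edge $b_i$. Then
\[
\bar V|_{I_K}\simeq\chi_j\oplus\chi_{h-j},
\]
and $\bar V$ is irreducible if and only if an odd number of the $f$ edges are falling. In the reducible case the characters are given on all of $G_K$ by \eqref{constant}.
\end{theorem}

Fix the $b_i$ and move the points $P_i$ along their edges. If an odd number of edges are falling, then $\gamma=(\gamma_i)$ sweeps out an $f$-dimensional parallelotope. Otherwise it stays in a hyperplane on which some sum $\sum\pm\gamma_i$ is an integer. So tiles with irreducible reduction are bounded by walls with reducible reduction. For $f\ge2$ the total slope $\sum\gamma_i$ can vary along a wall. A generalization of the Breuil--Buzzard--Emerton conjecture must therefore involve signed sums.

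Our second theorem is such a generalization, and it has no goodness hypothesis. It concerns the region
\begin{equation}\label{range}
|p\gamma_i-\gamma_{i+1}|+2p^2\ \le\ (p-1)h_i\ \le\ p\gamma_i+\gamma_{i+1}-2p^2\qquad(i\in\Z/f).
\end{equation}
For $f=1$, and without the margins $2p^2$, this is Gouv\^ea's range $0\le v(a_p)\le\frac{k-1}{p+1}$ \cite{Gou}.

\begin{theorem}\label{bbe}
Let $N\ge1$ be an integer with $p\ge50N$. Suppose that $h_i\le p^N$ for all $i$ and that \eqref{range} holds. Assume that
\begin{equation}\label{nonint}
\textstyle\sum_{i\in\Z/f}\epsilon_i\gamma_i\notin\Z\quad\text{for every nonzero }(\epsilon_i)\in\{0,1,-1\}^f.
\end{equation}
Then $\bar V$ is induced from a character of $G_{K'}$. In particular, it is irreducible unless it is scalar on inertia. Moreover, $\bar V|_{I_K}$ depends only on the $h_i$ and the $\gamma_i$, and is given by the piecewise linear rule in Proposition~\ref{rule}.
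\end{theorem}

These results do not settle the reduction problem over $K$ completely. Theorem~\ref{zigzag} omits the edges that are not good; Proposition~\ref{cover} gives a simple condition on the slopes under which it applies. Theorem~\ref{bbe} omits larger weights and the slopes outside \eqref{range}. For $f=1$ it also omits half-integral slopes. If only \eqref{nonint} fails, then Proposition~\ref{recipe} still computes $\bar V$ by a finite procedure, but we have no closed formula.

The proofs have three ingredients.
\begin{enumerate}
\item[i)] An approximation lemma reads $\bar V$ off a basis of Kisin's module \cite{Kis} near a single point. Successive approximation in Kisin modules was used for large slopes by Bergdall--Levin \cite{BL} and Guzman \cite{Guz1}.
\item[ii)] Suitable bases come from hypergeometric Pad\'e approximants. Hypergeometric polynomials were used earlier by Yamashita--Yasuda to construct Wach modules over $\Q_p$ \cite{Yas}.
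\item[iii)] For Theorem~\ref{bbe}, we use a variant of Laffaille's iteration on lattices \cite{Laf}. It defines a non-expanding map of the Bruhat--Tits tree, and we compute enough of this map to control its fixed points.
\end{enumerate}

\section{Crystalline representations and Kisin modules}

\subsection{Definitions}

Let $\cO$ be the ring of integers of $E$ and $\F$ its residue field. Put $\pi=-p$, $K_\infty=K(\pi^{1/p^\infty})$ and $z=\pi/u$. For a series in $u$, put $v_\rho(\sum a_ku^k)=\min_k(v(a_k)+k\rho)$. For a matrix $X$, let $v_\rho(X)$ be the minimum over its entries, and put
\[
\kappa_\rho(X)=-v_\rho(X)-v_\rho(X^{-1})=v_\rho(\det X)-2v_\rho(X).
\]
All our matrices are $2\times2$. Note that $\kappa_\rho(XX')\le\kappa_\rho(X)+\kappa_\rho(X')$. For constant matrices we write $\kappa$. Bases are written as row vectors.

Kisin \cite[\S1.2]{Kis} attaches to $V$ vector bundles $\cM_i$ on the open disc $v(u)>0$ over $E$. They come with maps $\varphi:\cM_{i-1}\to\cM_i$, which extend $\varphi$ on $\mathbf D_{i-1}$ and are semilinear for $u\mapsto u^p$. We use the following facts.
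\begin{itemize}
\item[(K1)] On $v(u)>1/p$, the sections of $\cM_i$ are the $F_1e_{i,1}+F_2e_{i,2}$ such that $(u-\pi)^{h_i}F_1$ and $F_1-F_2$ are holomorphic. The map $\varphi^*\cM_{i-1}\to\cM_i$ is an isomorphism away from $u=\pi$.
\item[(K2)] Suppose that on an annulus $0<v(u)\le\rho$ there are bases $g_i$ of $\cM_i$ with $g_i=\varphi(g_{i-1})X_i$, where $X_i$ and $X_i^{-1}$ have coefficients in $\cO$. Then the $X_i$ define the \'etale $\varphi$-module attached contravariantly to a $G_{K_\infty}$-stable lattice in $V$. This follows from \cite[1.3.13, 2.1.5]{Kis} and the uniqueness of descent to the bounded Robba ring \cite[6.3.3]{Ked}.
\item[(K3)] The mod $p$ module of rank one with $\varphi(g_{i-1})=\bar a_iu^{j_i}g_i$, where $a_i\in\cO^\times$, corresponds to the reduction of the crystalline character $W$ for which $D_{\mathrm{cris}}(W^*)$ has jumps $j_i$ and $\varphi^f=\prod a_ip^{j_i}$. On inertia this reduction is $\chi_j$ \cite[\S6]{GLS}.
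\end{itemize}
These facts apply equally over unramified extensions of $K$. Since $G_{K_\infty}$ surjects onto the tame quotient of $G_K$, the reductions $\bar X_i$ in (K2) determine $\bar V$.

\subsection{An approximation lemma}

It is convenient to allow fractional powers of $u$. Given $x_{i,1},x_{i,2}\in\Z_{(p)}$, we say that a matrix has \emph{type $i$} if its $(r,r')$ entry is $u^{x_{i,r}-x_{i,r'}}$ times a Laurent series. Let $\varepsilon$ be the least positive exponent allowed in any of these types.

\begin{lemma}\label{approx}
Let $1/p<\rho<1$. Let $Y_i=(Y_{i,1},Y_{i,2})$ be such that the $u^{x_{i,r}}Y_{i,r}$ form a basis of $\cM_i$ on $\rho\le v(u)\le p\rho$. Suppose that on the circle $v(u)=\rho$ we have
\[
Y_i=\varphi(Y_{i-1})\,\varphi(Z_{i-1})^{-1}X_i.
\]
Here $Z_i$ has type $i$, the matrix $Z_i-1$ involves only positive powers of $u$, and $X_i^{\pm1}$ converge on $0<v(u)\le\rho$ with coefficients in $\cO$. Assume that for all $i$,
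\[
\kappa_\rho(X_i)<\min\big(v_{p\rho}(Z_{i-1}-1),\ (p-1)\rho\varepsilon\big).
\]
Then the reduction of some $G_{K_\infty}$-stable lattice in $V$ has a $\varphi$-module with bases $(u^{x_{i,r}}g_{i,r})_r$ such that $g_i=\varphi(g_{i-1})\bar X_i$.
\end{lemma}

\begin{proof}
Let $\eta>0$ be the least difference between the two sides of these inequalities. Consider the tuples $(G_i)$ such that $G_i$ has type $i$, the matrix $G_i-1$ has only positive powers, and $v_\rho(G_i-1)\ge\eta$. On series with only positive powers, $\varphi$ increases $v_\rho$ by at least $(p-1)\rho\varepsilon$. Hence the matrix
\[
J_i=X_i^{-1}\varphi(Z_{i-1}G_{i-1})^{-1}X_i,
\]
which has type $i$, satisfies $v_\rho(J_i-1)\ge\eta$.

Let $[\ ]_+$ denote the part with positive powers. The equation $G_i'=1-[(J_i-1)G_i']_+$ has a unique solution, and $v_\rho(G'_i-1)\ge\eta$. The map $J_i\mapsto G'_i$ does not increase distances, so $(G_i)\mapsto(G_i')$ is a contraction. At its fixed point, $H_i=J_iG_i$ has no positive powers and $v_\rho(H_i-1)>0$. So $H_i^{\pm1}$ converge on $0<v(u)\le\rho$, are integral, and reduce to $1$.

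Put $g_i=Y_iG_i$. Then $g_i=\varphi(g_{i-1})X_iH_i$ on $v(u)=\rho$. By (K1), this equation extends the corresponding bases to $v(u)\ge\rho/p$, then to $v(u)\ge\rho/p^2$, and so on. Now apply (K2).
\end{proof}

\subsection{Sections attached to polynomials}

Let $\psi\in E[T]$ have degree less than $h_i$. Let $w,x_1,x_2\in\Z_{(p)}$, and fix a root of $\pi$ to define the fractional powers of $z$ that occur. For $c=1,2$, put
\begin{equation}\label{section}
F_c=\sum_{k\in w+\Z,\ k\le x_c}\psi(k)z^k=-\sum_{k\in w+\Z,\ k>x_c}\psi(k)z^k.
\end{equation}
The two series are the expansions at $z=\infty$ and at $z=0$ of one element of $z^wE(z)$. It has a pole of order $\deg\psi+1$ at $z=1$, and no other pole with $z\neq0,\infty$. The difference $F_1-F_2$ is a finite sum. So $u^w(F_1,F_2)$ is a section of $\cM_i$ on the punctured disc $v(u)>1/p$.

The coefficients will be controlled by the following lemma.

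\begin{lemma}\label{kummer}
Let $R(T)=(T-a)(T-a-1)\cdots(T-a')$ with $a\le a'$ integers. Let $k\notin[a,a']$ and $\ell\ge1$ be integers. Then
\[
v(R(k+\ell))\ge v(R(k))-\max\{v(l): l\ne0,\ k-a'\le l<k-a'+\ell\}.
\]
\end{lemma}

\begin{proof}
We have $v(R(k))=\sum_{e\ge1}N_e(k)$, where $N_e(k)$ counts the roots congruent to $k$ modulo $p^e$. Each $N_e$ takes at most two consecutive values, and it drops from $k'$ to $k'+1$ only if $p^e\mid k'-a'$. Suppose that $N_e(k+\ell)<N_e(k)$. Then $p^e$ divides some $l$ with $k-a'\le l<k-a'+\ell$. If this $l$ is $0$, then $k<a$, and $N_e(k)>0$ gives $p^e\le a'-k$. So we may take $l=-p^e$ instead. Thus every such $e$ is at most the stated maximum.
\end{proof}

\section{Proof of the zig-zag formula}\label{sec-zigzag}

We prove Theorem~\ref{zigzag} by constructing bases to which Lemma~\ref{approx} applies.

\medskip\noindent\textbf{The exponents.}
There are unique numbers $m_i\in(n_i,n_i+1)$ with
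\[
pm_{i-1}=\begin{cases}b_i+(m_i-n_i)&\text{if the edge $b_i$ is rising,}\\ b_i+1-(m_i-n_i)&\text{if it is falling,}\end{cases}
\]
since these equations express $m_{i-1}$ as a contracting function of $m_i$. Goodness gives
\begin{equation}\label{good}
|pm_i-l|>3v(l)+1\quad\text{for every nonzero multiple $l$ of $p$.}
\end{equation}
Define $x_{i,c}\in\Z_{(p)}$ and $y_{i,c}=px_{i-1,c}$ by
\[
x_{i,2}-x_{i,1}=m_i,\qquad (y_{i,1}-x_{i,1})+(y_{i,2}-x_{i,2})=h_i.
\]

Fix $i$ and drop it from the notation. Put $M=pm_{i-1}=y_2-y_1$, $\xi_1=m-n$ and $\xi_2=1-\xi_1$. Both $\xi_r$ exceed $4/p$. Let $\sigma$ be the identity of $\{1,2\}$ if the edge is rising, and the transposition if it is falling. From $y_1-x_1=\frac12(h+m-M)$ and $x_2-y_1=\frac12(m+M-h)$, we find
\[
x_1<y_1\le x_2-1,\qquad x_2<y_2,\qquad y_{\sigma r}-x_r=j^{(r)}.
\]
In particular, $[x_1,y_1)\cup[x_2,y_2)$ contains exactly $h$ points of each class modulo $\Z$.

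\medskip\noindent\textbf{The basis.}
Let $\psi_r$ be the monic polynomial whose roots are the points of $x_r+\Z$ in $(x_1,y_1)\cup(x_2,y_2)$. It has degree $h-1$. Let $Y$ be the matrix whose $r$-th column is \eqref{section} for $\psi=\psi_r$ and $w=x_r$. Its $c$-th row begins with $\psi_c(x_c)z^{x_c}$ in column $c$ at $z=\infty$. It begins with $-\psi_{\sigma c}(y_c)z^{y_c}$ in column $\sigma c$ at $z=0$. Listing the roots gives the following values up to sign, with $A,B,C,D$ taken at the valley end of the edge $b$:
\begin{equation}\label{table}
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|cccc}
&\psi_1(x_1)&\psi_2(x_2)&\psi_{\sigma1}(y_1)&\psi_{\sigma2}(y_2)\\\hline
\text{rising}&(A-1)!\,D!/n!&B!\,n!/C!&(A-1)!\,b!/C!&B!\,D!/b!\\
\text{falling}&A!\,(D-1)!/n!&B!\,n!/C!&A!\,b!/C!&B!\,(D-1)!/b!
\end{array}
\end{equation}
The function $z^{-x_1-x_2}\det Y$ is rational. Its only pole is at $z=1$ and has order at most $h$, and it vanishes to order at least $h$ at $z=0$. Therefore
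\begin{equation}\label{det}
\det Y=\psi_1(x_1)\psi_2(x_2)\,z^{y_1+y_2}(z-1)^{-h}.
\end{equation}
By (K1), the columns of $Y$, multiplied by $u^{x_r}$, form a basis of $\cM_i$ on the punctured disc $v(u)>1/p$.

Put $\Omega=Y^{-1}z\,dY/dz$. Near $z=1$, the matrix $Y$ is the product of a constant matrix, $\diag((z-1)^{-h},1)$, and a holomorphic invertible matrix. So $\Omega$ has a simple pole there. Also $\Omega_{rr'}\in z^{x_{r'}-x_r}\Q(z)$, and $\Omega$ tends to $\diag(x_r)$ at $\infty$ and to $\diag(y_{\sigma r})$ at $0$. This determines $\Omega$ up to two constants. All four entries of $Y$ have the same leading term at $z=1$, so the columns of $(1-z)\Omega$ sum to $h$ there. Hence
\begin{equation}\label{ode}
\Omega=\begin{pmatrix}x_1&0\\0&x_2\end{pmatrix}+\frac1{1-z}\begin{pmatrix}j^{(1)}&j^{(1)}z^{\xi_1}\\ j^{(2)}z^{\xi_2}&j^{(2)}\end{pmatrix}.
\end{equation}

\medskip\noindent\textbf{The normalization.}
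Multiply the $r$-th column of $Y$ by a constant $q_r$, and for $\{r,r'\}=\{1,2\}$ put
\[
\mu_r=\xi_r+v(j^{(r)}q_{r'}/q_r).
\]
The sum $\mu_1+\mu_2$ is the horizontal length of the edge. Choose $q_2/q_1$ so that $\mu_1$ is the horizontal distance from $P=(s,t)$ to the valley end. Then $\mu_2$ is the distance to the peak end, and
\begin{equation}\label{st}
s=M+v\Big(\frac{q_{\sigma2}\,\psi_{\sigma2}(y_2)}{q_{\sigma1}\,\psi_{\sigma1}(y_1)}\Big),\qquad t=m+v\Big(\frac{q_2\,\psi_2(x_2)}{q_1\,\psi_1(x_1)}\Big).
\end{equation}
Indeed, for $\mu_1=0$ this follows from \eqref{vertex} and \eqref{table}, because $p\nmid b+1$. Both sides then vary in the same way with $\mu_1$.

Write the rescaled matrix as
\[
Y=\diag\big(q_c\psi_c(x_c)z^{x_c}\big)\,Z^+=-\diag\big(q_{\sigma c}\psi_{\sigma c}(y_c)z^{y_c}\big)\,\Sigma\,Z^-,
\]
where $\Sigma$ is the permutation matrix of $\sigma$. Then $Z^+-1$ has only positive powers of $u$, and $Z^--1$ has only negative powers. Restoring the indices, we get $Y_i=\varphi(Y_{i-1})\varphi(Z^+_{i-1})^{-1}X_i$, where
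\begin{equation}\label{theta}
X_i=\diag(\theta_{i,1},\theta_{i,2})\,\Sigma_iZ_i^-,\qquad
\theta_{i,c}=-\frac{\pi^{(p-1)x_{i-1,c}}}{\alpha_{i,c}}\cdot\frac{q_{i,\sigma c}\,\psi_{i,\sigma c}(y_{i,c})}{q_{i-1,c}\,\psi_{i-1,c}(x_{i-1,c})}.
\end{equation}
By \eqref{st}, $v(\theta_{i,2}/\theta_{i,1})=s_i-t_{i-1}-\gamma_i=0$. Weak admissibility gives $\sum v(\alpha_{i,1}\alpha_{i,2})=\sum h_i$, and this equals $(p-1)\sum(x_{i,1}+x_{i,2})$. With \eqref{table}, it follows that $\sum v(\theta_{i,1}\theta_{i,2})=0$. So we may multiply each pair $(q_{i,1},q_{i,2})$ by a constant to make all the $\theta_{i,c}$ units.

\medskip\noindent\textbf{The estimates.}
Take $\rho=2/3$. Each $\psi_r$ is a product of two factors, one for each interval. In the row of $Y$ with index $c$, the factor for $(x_c,y_c)$ has its least valuation at the first term of either expansion, where it is a factorial up to sign. The other factor is nonzero at the first term, since $y_1\le x_2-1$. We apply Lemma~\ref{kummer}, or its mirror image, to this other factor.

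Consider $Z^-$. By \eqref{ode}, its off-diagonal entry $(r,r')$ begins with
\[
\frac{j^{(r)}q_{r'}}{q_r\,l}\,z^{\xi_r},\qquad l=y_{\sigma r}+\xi_r-y_{\sigma r'}\in\{\pm b,\pm(b+1)\}.
\]
This coefficient has valuation $\mu_r-\xi_r$. In any entry, the coefficient $\ell$ steps after the first loses at most $v(l)$ in valuation, for some nonzero integer $l$ at distance less than $\ell+1$ from $\pm M$. By \eqref{good}, the loss is at most $\ell/3$. Since $z=\pi/u$, the matrix $Z^-$ has integral coefficients in $u$, and
\begin{equation}\label{Zbar}
\bar Z^-_{rr}=1,\qquad \bar Z^-_{rr'}=0\ \text{ for $r\ne r'$, unless }\mu_r=0.
\end{equation}
We also get $v_\rho(Z^-)>-2/3$. As $\det Z^-=(1-z)^{-h}$, the inverse of $X_i$ is integral and $\kappa_\rho(X_i)<4/3$.

Consider $Z^+$. By \eqref{good}, a nonzero integer $l$ within $\delta$ of $\pm m$ has $v(l)\le(p\delta-4)/3$. So a later term $z^{-\delta}$ of any entry loses at most $(p\delta-4)/3$ relative to the first term. By \eqref{ode}, the off-diagonal entry $(r,r')$ begins with
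\[
-\frac{j^{(r)}q_{r'}}{q_r\,l}\,z^{-\delta_0},\qquad \delta_0=1-\xi_r,\quad l=x_r-\delta_0-x_{r'}.
\]
This coefficient has valuation at least $\delta_0-1-(p\delta_0-4)/3$. Now $v_{p\rho}(z^{-1})=2p/3-1$. So $v_{p\rho}$ is at least $(p\delta_0+1)/3>5/3$ on this first term. On the term $\ell\ge1$ steps later it is at least $5/3+\ell(p/3-1)$. On the diagonal term $z^{-\ell}$ it is at least $4/3+\ell(p/3-1)$. Thus $v_{p\rho}(Z^+-1)>4/3$. Finally, $\varepsilon>4/p$ gives $(p-1)\rho\varepsilon>4/3$.

\medskip\noindent\textbf{Conclusion.}
Lemma~\ref{approx} applies. By \eqref{Zbar} and the definition of a strand, column $c_i$ of $\bar Z_i^-$ is a standard basis vector. So the vectors $g_i'=u^{x_{i,c_i}}g_{i,c_i}$ satisfy
\begin{equation}\label{line}
\varphi(g'_{i-1})=\bar\theta_{i,c_{i-1}}^{-1}u^{j_i}g'_i.
\end{equation}
By (K3) over $K'$, the character $\chi_j$ occurs in $\bar V|_{I_K}$. The other character is $\chi_{h-j}$, by the determinant. If an even number of edges are falling, the strand has period $f$ and $\bar V$ is reducible. Otherwise $j_{i+f}=h_i-j_i$, so the two characters are exchanged by Frobenius. Since $j_i=px_{i-1,c_{i-1}}-x_{i,c_i}$, they are the characters $\omega_{2f}^{(p^{2f}-1)x_{0,c}}$ for $c=1,2$. They are distinct because $m_0\notin\Z$, so $\bar V$ is irreducible. This proves Theorem~\ref{zigzag}, apart from the constants, which are computed in Section~\ref{sec-constants}. \qed

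\begin{proposition}\label{cover}
Let $N\ge1$ be an integer. Suppose that $h_i\le p^N$ for all $i$, that \eqref{range} holds, and that each $\gamma_i$ has distance at least $5N+3$ from $(p-1)\Z$. Then $V$ satisfies the hypothesis of Theorem~\ref{zigzag}.
\end{proposition}

\begin{proof}
Applying \eqref{range} to the largest $\gamma_i$ shows that all $\gamma_i\le p^N$. Put $n_{i-1}=\lfloor\gamma_i/(p-1)\rfloor$. By \eqref{range}, the vertices $b\in pn_{i-1}+[0,p]$ of $\cZ(h_i,n_i)$ are defined. Each of the integers
\[
\frac{n!}{A!\,C!},\qquad\frac{D!}{B!\,n!},\qquad\frac{b!}{B!\,C!},\qquad\frac{D!}{A!\,b!}
\]
has the form $\binom{a}{a'}$ or $a\binom{a-1}{a'}$ with $a<p^{N+1}$, so its valuation is at most $N$. Hence these vertices satisfy $|s-b|\le N$ and $t\in n_i+[-N,N+1]$. The edges with $b\in pn_{i-1}+[3N+2,p-3N-2]$ are good.

Over $pn_{i-1}+[4N+3,p-4N-2]$, the zig-zag is therefore the graph of a continuous function $\zeta_i$, and every edge meeting this graph is good. The map $t\mapsto\zeta_i(\gamma_i+t)$ sends $n_{i-1}+[-N,N+1]$ into $n_i+[-N,N+1]$. The composite of these $f$ piecewise linear maps has a rational fixed point. This gives an orbit, and we choose the edges at the vertices so that it has a strand.
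\end{proof}

\section{Proof of the theorem on non-integral slopes}

In this section $p\ge50N$, $h_i\le p^N$, and \eqref{range} holds. Condition \eqref{nonint} is not used before \S\ref{sec-end}. Let $n_{i-1}$ now be an integer nearest to $\gamma_i/(p-1)$, and put
\[
M_i=pn_{i-1},\qquad \delta_i=\gamma_i-(p-1)n_{i-1},\qquad \nu_i=\tfrac12(h_i+n_i-M_i),\qquad \beta_i=\diag(\alpha_{i,1},\ \pi^{n_{i-1}-M_i}\alpha_{i,2}).
\]
Then $|\delta_i|\le\frac{p-1}2$. By \eqref{range}, we have $0<n_i<p^N$, so $v(M_i)\le N$, and
\begin{equation}\label{margin}
\nu_i>p/2,\qquad \nu_i+M_i-n_i>p/2,\qquad n_i-\nu_i>p/2.
\end{equation}

\subsection{A map of the tree}

A lattice $\Lambda\subset E^2$ defines a valuation $w$ on $E^2$ and on $\wedge^2E^2$. Its \emph{state} is the pair $(w_1,w_2)$, where $w_c=w(e_c)-\frac12w(e_1\wedge e_2)$. We regard homothety classes of lattices, over all finite $E$, as the rational points of a tree. The distance from $\cO^2$ to $Q\cO^2$ is $\kappa(Q)$. The diagonal lattices form the \emph{axis}. The \emph{height} $w_1-w_2$ is the position of the projection of $\Lambda$ to the axis, and the \emph{depth} $-w_1-w_2$ is its distance from the axis. The lattice is stable under $\diag(0,a)$ if and only if its depth is at most $v(a)$. The lattice $\beta_i\Lambda$ has state
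\[
(\tilde w_1,\tilde w_2)=(w_1+\delta_i/2,\ w_2-\delta_i/2).
\]

Fix $i$ and drop it from the notation. Let $\cP$ be the $E[u]$-module of pairs $F=(F_1,F_2)$ such that $F_1$ and $u^nF_2$ lie in $(u-\pi)^{-h}E[u]$, and $F_1-F_2$ is regular at $\pi$. It is free of rank two. Put
\[
\ev(F)=(F_1,z^{-n}F_2)|_{u=0},\qquad \iota(F)=(F_1,z^{-M}F_2)\in E((z))^2.
\]
The map $\ev$ identifies $\cP/u\cP$ with $E^2$. Any basis $Y$ of $\cP$ is a basis of $\cM_i$ on the punctured disc $v(u)>1/p$, and as in \eqref{det},
\begin{equation}\label{det2}
\det\iota(Y)=\det\ev(Y)\cdot z^{2\nu}(z-1)^{-h}.
\end{equation}

Given $\Lambda$, let $\cP^\circ$ be the set of $F\in\cP$ such that every coefficient of $\iota(F)$, as a series in $u$, lies in $\beta\Lambda$. Define
\[
\Theta_i(\Lambda)=\ev(\cP^\circ).
\]
The $\cO[u]$-module $\cP^\circ$ is finitely generated, and its reduction $\bar\cP$ embeds in $\bar\Lambda[u^{\pm1}]$ by $\beta^{-1}\iota$. So $\cP^\circ$ is projective, and hence free \cite{Ses}. Let $Y$ be a basis of $\cP^\circ$ and $Q$ a basis of $\beta\Lambda$, and define $X$ by $\iota(Y)=QX$. Then $X$ and $X^{-1}$ have integral coefficients. By \eqref{det2},
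\begin{equation}\label{det3}
\det\bar X\in\F^\times u^{-2\nu},\qquad v(\det\Theta_i\Lambda)=v(\det\beta\Lambda)-2\nu.
\end{equation}
The map $\Theta_i$ commutes with scalars and with extension of $E$, and it preserves inclusions. So it is a non-expanding map of the tree.

Let $\cC_i$ be the convex set of lattices of depth at most $v(pn_i)$ and at distance at most $7N$ from $\cO^2$.

\begin{proposition}\label{recipe}
\begin{enumerate}
\item[(a)] If $\Lambda\in\cC_{i-1}$, then $\Theta_i\Lambda\in\cC_i$, and its distance from $\cO^2$ is less than $7N$. The elementary divisors of $\bar X$ are $u^{-\nu\pm a}$ with $0\le2a\le p-2$.
\item[(b)] The composite $\Theta=\Theta_f\cdots\Theta_1$ has a fixed point in $\cC_0$.
\item[(c)] Let $\Lambda_0\in\cC_0$ be a fixed point and put $\Lambda_i=\Theta_i\Lambda_{i-1}$. Choose bases $Y_i$ of the modules $\cP_i^\circ$, and use the bases $\beta_i\ev(Y_{i-1})$ of $\beta_i\Lambda_{i-1}$ to define $X_i$. Then $g_i=\varphi(g_{i-1})\bar X_i$ defines the $\varphi$-module of the reduction of a $G_{K_\infty}$-stable lattice in $V$.
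\end{enumerate}
\end{proposition}

\begin{proof}
(a) The operator $\partial=(u-\pi)u\,d/du$ preserves $\cP$, and
\[
\iota(\partial F)=(u-\pi)\big(u\tfrac{d}{du}-\diag(0,M)\big)\iota(F),\qquad \ev(\partial F)=\diag(0,\pi n)\ev(F).
\]
As $\beta\Lambda$ is stable under $\diag(0,M)$, the operator $\partial$ preserves $\cP^\circ$. This gives the bound on the depth.

For the rest we compare $Y$ with an explicit basis. Choose an integer $g\equiv2\nu\pmod 2$ within $1$ of the height of $\beta\Lambda$. Then $|g|\le7N+\frac{p+1}2$. Put $y_1=\nu-g/2$ and $y_2=\nu+M+g/2$. By \eqref{margin}, $0<y_1<n<y_2$. The polynomial
\[
\psi=\binom{T-1}{y_1-1}\binom{T-n-1}{y_2-n-1}
\]
has degree $h-2$ and takes integer values on $\Z$. Apply \eqref{section} to $\psi$ and $T\psi$, with $w=x_1=0$ and $x_2=n$. This gives a matrix
\[
Y^0=\diag(1,z^n)Z^+=\diag(z^{y_1},z^{y_2})Z^-,\qquad Z^\pm\in M_2(\Z[[z^{\mp1}]]).
\]
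The number $\Delta=\det\ev(Y^0)=\pm n\binom{y_2-1}{n}\binom{n-1}{y_1-1}$ has valuation at most $3N-1$. As in \eqref{det}, $\det Y^0=\Delta z^{h+n}(z-1)^{-h}$. So $Y^0$ is a basis of $\cP$, and $\kappa_\rho(Z^-)\le3N-1$ for $0\le\rho<1$.

Write $Y=Y^0U$ with $U\in\mathrm{GL}_2(E[u])$. The lattice $\beta\Lambda$ is within $N+1$ of the point of height $g$ on the axis. Therefore
\[
X=Q'\,u^{-\nu}\diag(u^{g/2},u^{-g/2})\,Z^-U,
\]
with $Q'$ constant and $\kappa(Q')\le N+1$. Since $\kappa_0(X)=0$, we get $\kappa_0(U)\le4N$. Since $U$ and $U^{-1}$ are polynomial, the same bound holds for $\kappa_\rho(U)$ with $\rho\ge0$, and for $\kappa(U(0))$. Hence
\begin{equation}\label{bounds}
\kappa(\ev Y)\le7N-1,\qquad \kappa_\rho(X)\le8N+|g|\le15N+\tfrac{p+1}2\quad(0\le\rho<1).
\end{equation}
The first inequality bounds the distance from $\cO^2$. Next, $v_0(\det X)=0$ gives
\[
2v(Q')+2v_0(U)=-v(\Delta)-\kappa(Q')-\kappa_0(U)\ge-8N.
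\]
So the coefficient of $u^{-k}$ in $X$ has valuation at least $k-\nu-|g|/2-4N$. With \eqref{det3}, this gives $2a\le|g|+8N\le p-2$.

(b) The set $\cC_0$ has finitely many points defined over $E$, so $\Theta$ has a periodic orbit in it. Being non-expanding, $\Theta$ fixes the circumcenter of this orbit.

(c) By \eqref{det3} and weak admissibility, $\Lambda_f$ equals $\Lambda_0$, not only up to homothety. Put $Z_i=\ev(Y_i)^{-1}Z_i^+U_i$. Then $Y_i=\varphi(Y_{i-1})\varphi(Z_{i-1})^{-1}X_i$. The matrix $Z_i$ is a power series in $z^{-1}$ with constant term $1$, and its coefficients have valuation at least $-v(\Delta)-\kappa_0(U)\ge-7N$. So $v_{p\rho}(Z_i-1)\ge p\rho-1-7N$. Since $p>44N+3$, we have $p-1-7N>15N+\frac{p+1}2$. By \eqref{bounds}, Lemma~\ref{approx} applies with all $x_{i,r}=0$ and $\rho$ close to $1$.
\end{proof}

The directions in the tree at $\Lambda$ are the lines $L\subset\bar\Lambda$. The point $\Lambda(s)$ at a small distance $s$ in the direction $L$ is obtained from a basis of $\Lambda$ whose first vector lifts $L$, by giving the two vectors the valuations $s/2$ and $-s/2$. Define the integer $j(L)$ by
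\[
\bar\cP\cap L[u^{\pm1}]=u^{-j(L)}L[u].
\]
This is a direct summand of $\bar\cP$. Let $\Theta_{i*}L$ be its image in $\bar\cP/u\bar\cP=\overline{\Theta_i\Lambda}$.

\begin{lemma}\label{tangent}
Let $\Lambda\in\cC_{i-1}$.
\begin{enumerate}
\item[(a)] For small $s$, the point $\Theta_i(\Lambda(s))$ is at distance $s$ from $\Theta_i\Lambda$, in the direction $\Theta_{i*}L$.
\item[(b)] If the elementary divisors of $\bar X$ are distinct, then $\Theta_{i*}$ takes at most two values.
\item[(c)] At any fixed point of $\Theta$ in $\cC_0$, the composite $\Theta_*$ fixes a line $L_0$ if and only if $\bar V$ is reducible. In that case $\chi_j$ occurs in $\bar V|_{I_K}$, where $L_i=\Theta_{i*}L_{i-1}$ and $j_i=j(L_{i-1})$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a basis of $\cP^\circ$ whose first vector lifts a generator of $u^{-j(L)}L[u]$. For small $s$ it stays orthogonal for the valuation defined by $\Lambda(s)$, with values $s/2$ and $-s/2$. This gives (a).

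The matrix $R=u^{a-\nu}\bar X^{-1}$ is polynomial, with elementary divisors $1$ and $u^{2a}$. If $x$ spans $L$, then $\Theta_{i*}L$ is spanned by the lowest coefficient of $Rx$. For $a>0$ the matrix $R(0)$ has rank one, which gives (b).

If $\Theta_*$ fixes $L_0$, then in the bases just chosen all the $\bar X_i$ are upper triangular, with first entry a constant times $u^{-j_i}$. Now use Proposition~\ref{recipe}(c) and (K3). Conversely, a submodule of rank one is given by primitive vectors $x_i\in\F[[u]]^2$, with $x_i$ proportional to $R_i\,x_{i-1}(u^p)$. The vector $R_ix_{i-1}(0)$ vanishes to order at most $2a<p$. So $x_i(0)$ is proportional to its lowest coefficient, and $x_0(0)$ spans a fixed line.
\end{proof}

\subsection{The effect on states}

Again fix $i$ and $\Lambda\in\cC_{i-1}$. Let $(\tilde w_1,\tilde w_2)$ be the state of $\beta\Lambda$, and let $d\le v(M)$ be its depth. Put
\[
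k_0=\Big\lceil\nu-\frac{p-1}2\Big\rceil,\qquad \Phi=\prod_{0<k<k_0}(T-k)\prod_{n<k<k_0+M}(T-k).
\]
Let $\Psi$ be one of $\Phi$, $\Phi_1=(T-n)\Phi$, $\Phi_2=T\Phi$ and $\Phi^*=T(T-n)\Phi$. For $k_0\le k<k_0+p$, put
\begin{gather*}
a_1(k)=k+\tilde w_1+v(\Psi(k)),\qquad a_2(k)=k+\tilde w_2+v(\Psi(k+M)),\\
\ell^-(k)=\min(a_1(k),a_2(k)),\qquad \ell^+(k)=\max(a_1(k),a_2(k))+v(M)+d.
\end{gather*}
These numbers are finite by \eqref{margin}. Let $S(\Psi)$ be the sum of the $h-\deg\Psi$ smallest of the $2p$ numbers $\ell^\pm(k)$. It is a continuous piecewise linear function of the state.

\begin{proposition}\label{state}
Suppose that $\tilde w_1-\tilde w_2\notin\Z$ or that $d=0$. Then $\Theta_i\Lambda$ has the state
\[
w_1'=S(\Phi_1)-S(\Phi^*)-v(n\Phi(0))-\nu,\qquad w_2'=S(\Phi_2)-S(\Phi^*)-v(n\Phi(n))-\nu.
\]
For a line $L\subset\bar\Lambda$, if the hypothesis also holds at $\Lambda(s)$ for small $s$, then $S(\Phi)$ has derivative $j(L)-\nu$ at $s=0^+$.
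\end{proposition}

\begin{proof}
Scale $\beta\Lambda$ to have unit determinant. Let $W\subset\cP$ consist of the $F$ for which $\iota(F)$ has no term $z^k$ with $k<k_0$. These are the sections \eqref{section}, with $w=x_1=0$ and $x_2=n$, of the multiples $\psi$ of $\Phi$ of degree less than $h$. So $\dim W=2\nu-2k_0+2$. By Proposition~\ref{recipe}(a), we have
\[
u^{-k_0}\bar\Lambda[u]\subset\bar\cP\subset u^{-(k_0+p-1)}\bar\Lambda[u].
\]
The reduction $\bar W$ of $W\cap\cP^\circ$ injects into $\bar\cP/u^{1-k_0}\bar\Lambda[u]$. By \eqref{det3} the dimensions agree, so this is an isomorphism. Hence $\bar W$ surjects onto $\bar\cP/u\bar\cP$, and $\Theta_i\Lambda$ is the image of $W\cap\cP^\circ$ under $\psi\mapsto(\psi(0),\psi(n))$. The second inclusion shows that the valuation on $W$ is
\[
\psi\longmapsto\min_{k_0\le k<k_0+p}\ \big(k+\tilde w(\psi(k),\psi(k+M))\big),
\]
where $\tilde w$ is the valuation of $\beta\Lambda$.

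We claim that $\Psi\wedge T\Psi\wedge\dots\wedge T^{J-1}\Psi$, with $J=h-\deg\Psi$, has valuation $S(\Psi)$. Applied to $\psi=\Psi R$, the formula above defines a valuation on the ring
\[
\mathcal L=\cO[T]\Big/\prod_k(T-k)(T-k-M)=\prod_k\mathcal L_k,\qquad \mathcal L_k=\cO[T]/(T-k)(T-k-M).
\]
The factors $\mathcal L_k$ are orthogonal. Multiplication by $T$ does not decrease the valuation, because $d\le v(M)$. So $1$ has the least valuation in $\mathcal L_k$, and all units of $\mathcal L_k$ have this valuation. It follows that $\mathcal L_k$ has an orthogonal basis $1$, $T-k'$, with $k'$ congruent to $k$ modulo the maximal ideal.

The values of $\Psi$ are integers. By our hypothesis on $\tilde w$, the valuation of $1\in\mathcal L_k$ is therefore $\ell^-(k)$. Taking determinants shows that $T-k'$ has valuation $\ell^+(k)$. Order these $2p$ basis vectors by valuation, with $1$ before $T-k'$ in each factor. The last $2p-J$ of them span an ideal of colength $J$ in $\bar{\mathcal L}$. Any such ideal is complementary to the polynomials of degree less than $J$. So the minor of $1,T,\dots,T^{J-1}$ on the first $J$ vectors is a unit. This proves the claim.

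The kernel of $\ev$ on $W$ consists of the multiples of $\Phi^*$. So $S(\Phi_c)-S(\Phi^*)$ is the valuation of $\ev(\Phi_c)$ for the lattice $\Theta_i\Lambda$. We have $\ev(\Phi_1)=-n\Phi(0)e_1$ and $\ev(\Phi_2)=n\Phi(n)e_2$. By \eqref{det3}, the valuation of $e_1\wedge e_2$ is $2\nu$. This gives the state.

Finally, $\bar W\cap L[u^{\pm1}]$ has dimension $j(L)-k_0+1$. The derivative of $S(\Phi)$ is this dimension minus $\frac12\dim W$.
\end{proof}

The next lemma is the reason that only the coefficients $0$ and $\pm1$ occur in \eqref{nonint}.

\begin{lemma}\label{classes}
Under the same hypothesis, each $w'_c$ is congruent modulo $\Z$ to one of $\nu\pm\tilde w_1$, $\nu\pm\tilde w_2$.
\end{lemma}

\begin{proof}
Congruences are modulo $\Z$. Let $\Psi$ be $\Phi_1$ or $\Phi_2$, and write $\Phi^*=(T-x)\Psi$. Since $2\nu\in\Z$, it suffices to show that $S(\Psi)-S(\Phi^*)$ is congruent to some $\pm\tilde w_c$. If the height is an integer and $d=0$, then all the numbers $\ell^\pm(k)$ are congruent to $\tilde w_1$, and this is clear.

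Otherwise $a_1(k)\ne a_2(k)$. Say that $k$ has \emph{color} $c$ if $a_c(k)$ is the smaller. Then $\ell^-(k)\equiv\tilde w_c\equiv-\ell^+(k)$. For each of our four polynomials there are integers $x_1,x_2$ with
\[
\frac{\Psi(T+1)}{\Psi(T)}=\frac{(T-x_1)(T-x_2)}{(T-k_0+1)(T-k_0-M+1)}.
\]
The denominator is a unit at $T=k$ and at $T=k+M$ for $k_0\le k\le k_0+p-2$. Also, if $v(k-x_r)\ne v(k+M-x_r)$, then the smaller of the two equals $v(M)$. We deduce:
\begin{itemize}
\item[$(*)$] The functions $a_1$ and $a_2$ are strictly increasing. Between two values of $k$ of different colors, both increase by more than $v(M)$.
\end{itemize}

The lists of numbers $\ell^\pm(k)$ for $\Psi$ and for $\Phi^*$ differ only at the index $k^*$ congruent to $x$ modulo $p$. Call the entries there $\ell^\pm$ and $\ell_*^\pm$ respectively; then $\ell^\pm\le\ell^\pm_*$. Suppose that $S(\Psi)$ uses $r$ of these entries and that $S(\Phi^*)$ uses $r_*$. The second sum has one term fewer, so we may take $r_*\le r$. The sums $\ell^-+\ell^+$ and $\ell_*^-+\ell_*^+$ are integers. Hence $S(\Psi)-S(\Phi^*)$ is congruent to plus or minus a single entry of one of the lists, unless $r=r_*=1$.

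In the remaining case,
\[
S(\Psi)-S(\Phi^*)=\ell^--\ell_*^-+\ell,\qquad \ell_*^-\le\ell\le\ell^+,
\]
where $\ell$ is an entry with index $k\ne k^*$. If $k^*$ has the same color in both lists, we are done. If not, the larger of the $a_c(k^*)$ for $\Psi$ increases by exactly $v(M)$ and becomes the smaller for $\Phi^*$. So $\ell^+-\ell_*^-=d\le v(M)$.

If $k>k^*$, apply $(*)$ to $\Phi^*$. It shows that $\ell=\ell^-(k)$ and that $k$ has the color of $k^*$. Thus $\ell\equiv\ell_*^-$, and the difference is congruent to $\ell^-$. If $k<k^*$, apply $(*)$ to $\Psi$. It shows that $\ell=\ell^+(k)$ and that $k$ has the color of $k^*$. Thus $\ell\equiv-\ell^-$, and the difference is congruent to $-\ell_*^-$.
\end{proof}

\subsection{End of the proof}\label{sec-end}

Assume \eqref{nonint}. It also holds for the $\delta_i$, since $\delta_i-\gamma_i\in\Z$.

\medskip\noindent\textbf{A fixed point with non-integral heights.}
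Define $\mathrm{pr}_i$ on $\cC_{i-1}$ as follows. It projects $\Lambda$ to the axis if $\beta_i\Lambda$ has integral height, and it fixes $\Lambda$ otherwise. This is a non-expanding retraction. As in Proposition~\ref{recipe}(b), there are $\Lambda_i\in\cC_i$, for $i\in\Z/f$, with $\Lambda_i=\Theta_i(\mathrm{pr}_i\Lambda_{i-1})$ in the tree. We claim that no $\beta_i\Lambda_{i-1}$ has integral height.

Suppose that $\beta_i\Lambda_{i-1}$ does, and let $i'$ be the next index where this happens, so that $i<i'\le i+f$. By Lemma~\ref{classes}, the two coordinates of the state of $\Lambda_i$ lie in the same class of $\frac12\Z/\Z$. Apply the lemma repeatedly. For $i<l\le i'$, the state of $\beta_l\Lambda_{l-1}$ satisfies
\[
\tilde w_{l,c}\equiv\eta_l+\tfrac12\sum_{i<r\le l}\pm\delta_r\pmod\Z.
\]
Here $\eta_l\in\frac12\Z$ does not depend on $c$, and the sign of $\delta_l$ is $+$ for $c=1$ and $-$ for $c=2$. So the height at $l=i'$ is congruent to a combination of at most $f$ consecutive $\delta_r$ with coefficients $0,\pm1$, the last coefficient being $1$. This contradicts \eqref{nonint}.

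Thus $\Lambda_0$ is a fixed point of $\Theta$, and Proposition~\ref{state} applies in a neighborhood of each $\Lambda_i$.

\medskip\noindent\textbf{The reduction is induced.}
An irreducible $\bar V$ is induced from $G_{K'}$, so suppose that $\bar V$ is reducible. By Lemma~\ref{tangent}, there are short segments $\Lambda_i(s)$, for $i\in\Z/f$, with $\Theta_i\Lambda_{i-1}(s)=\Lambda_i(s)$. Their states are $w_{i,c}+\epsilon_{i,c}s/2$, with $\epsilon_{i,c}=\pm1$. Each segment either lies on the axis, and then $\epsilon_{i,1}=-\epsilon_{i,2}$, or has constant height, and then $\epsilon_{i,1}=\epsilon_{i,2}$.

For each $i$ and $c$, one of the relations in Lemma~\ref{classes} holds, with the same integer difference, for infinitely many $s$. It therefore holds identically, and its sign is determined by the coefficients of $s$. So there are maps $\phi_i:\{1,2\}\to\{1,2\}$ with
\[
2\epsilon_{i,c}w_{i,c}\equiv2\epsilon_{i-1,\phi_ic}\,w_{i-1,\phi_ic}\pm\delta_i\pmod\Z.
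\]
Follow these relations once around $\Z/f$. If the composite of the $\phi_i$ has a fixed point, we get $\sum\pm\delta_i\in\Z$. We get the same if some segment lies on the axis, since then $\epsilon_{i,1}w_{i,1}=\epsilon_{i,2}w_{i,2}$. Both cases are excluded by \eqref{nonint}. So all the segments have constant height, each $\phi_i$ is a bijection, and their composite is the transposition.

Choose a small $s>0$ such that, for every $i$, the four numbers $\pm\tilde w_{i,c}(s)$ are distinct modulo $\Z$. By continuity and Lemma~\ref{classes}, the same affine relations hold at all nearby states. Let $\Lambda_0(s)$ have height $\eta$ and depth $d>0$. For small $\eta'\neq0$, the map $\Theta$ then sends a point of height $\eta+\eta'$ and depth $d$ to a point of height $\eta-\eta'$ and depth $d$. Both points have distance $2d+|\eta'|$ from the fixed point $\Lambda_0(s)$. So $\Theta$ maps the geodesic to the first point isometrically onto the geodesic to the second.

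Hence $\Theta$ fixes the point of height $\eta$ on the axis. At this point, $\Theta_*$ fixes the direction towards $\Lambda_0(s)$ and exchanges the two directions along the axis. By Lemma~\ref{tangent}(b), the corresponding matrices are $\bar X_i=u^{-\nu_i}G_i$ with $G_i\in\mathrm{GL}_2(\F[u])$. A change of bases congruent to $1$ modulo $u$ replaces each $G_i$ by $G_i(0)$. The product of these constant matrices exchanges two lines. So $\bar V$ is induced from $G_{K'}$, and it is scalar on inertia.

\medskip
It remains to give the rule for $\bar V|_{I_K}$. Let $T_i$ be the piecewise linear map $(w_1,w_2)\mapsto(w_1',w_2')$ of Proposition~\ref{state}, and let $S_i$ be the function $S(\Phi)$ at the index $i$. They depend only on the weights and the partial slopes. Call a path $w(s)$, $0\le s\le s_0$, \emph{periodic} if:
\begin{itemize}
\item it is the path of states of a geodesic of unit speed in $\cC_0$;
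\item it is fixed pointwise by $T_{2f}\cdots T_1$;
\item none of the heights $\tilde w_1-\tilde w_2$ met in these $2f$ steps is an integer.
\end{itemize}

\begin{proposition}\label{rule}
Under the hypotheses of Theorem~\ref{bbe}, a periodic path exists. For any periodic path, put
\[
j_i=\nu_i+\frac{d}{ds}\Big|_{s=0^+}S_i\big(T_{i-1}\cdots T_1w(s)\big)\qquad(1\le i\le2f).
\]
Then $\bar V|_{I_K}\simeq\chi_j\oplus\chi_j^{p^f}$.
\end{proposition}

\begin{proof}
Proposition~\ref{recipe} and Lemma~\ref{tangent} hold over the unramified extension of $K$ of degree $r$, with $\Theta^r$ in place of $\Theta$. Since $\bar V$ is reducible over $K'$, the map $\Theta^2$ fixes a segment starting at the point $\Lambda_0$ found above. A short enough piece of it gives a periodic path.

Now take any periodic path. After shortening it and enlarging $E$, we may assume that it comes from one edge of the tree over $E$. The oriented edges of this tree in $\cC_0$ with the same two end states form a finite set. By Proposition~\ref{state}, this set is stable under $\Theta^2$. So one of these edges is fixed by some $\Theta^{2r}$. It gives lines $L_i$ as in Lemma~\ref{tangent}(c), and $j(L_{i-1})=j_i$ by Proposition~\ref{state}. Thus $\chi_j$ occurs in $\bar V|_{I_K}$. As $\bar V$ is induced, the other character is $\chi_j^{p^f}$.
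\end{proof}

This completes the proof of Theorem~\ref{bbe}. \qed

\section{Unramified constants}\label{sec-constants}

We return to Theorem~\ref{zigzag} and suppose that an even number of edges are falling. Take $n=n_i$ and $b=b_i$, and take $A,B,C,D$ at the valley end of the edge $b_i$. Define $\varrho_i$ by the following table:
\[
\renewcommand{\arraystretch}{2.1}
\begin{array}{c|cccc}
(c_{i-1},c_i)&(1,1)&(2,2)&(1,2)&(2,1)\\\hline
\varrho_i&\dfrac{C!\,D!}{n!\,b!}&\dfrac{n!\,b!}{C!\,D!}&(-1)^{C+1}\dfrac{B!\,n!}{A!\,b!}&(-1)^{C}\dfrac{A!\,b!}{B!\,n!}
\end{array}
\]
Then one of the two characters in $\bar V$ is the reduction of the crystalline character $W$ for which $D_{\mathrm{cris}}(W^*)$ has jumps $j_i$ and
\begin{equation}\label{constant}
\varphi^f=\prod_{i=1}^f\varrho_i\,\alpha_{i,c_{i-1}}.
\end{equation}
The other character is determined by $\det V$.

To see this, multiply the constants in \eqref{line} over one period, using \eqref{theta}. The $q_{i,r}$ cancel, and $(p-1)\sum x_{i,c_i}=\sum j_i$. By (K3) we obtain \eqref{constant} with
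\[
\varrho_i=(-1)^{j_i+1}\,\frac{\psi_{i,c_i}(x_{i,c_i})}{\psi_{i,c_i}(y_{i,c_{i-1}})}.
\]
The absolute value of this quotient is read from \eqref{table}. Its sign is given by the number of roots between the two arguments, which is $A-1$, $B$, $0$ and $h-1$ in the four cases.

We end by comparing with known results for $f=1$. Let $\omega$ be the mod $p$ cyclotomic character, and let $\mu_\lambda$ be the unramified character taking geometric Frobenius to $\lambda$. On a good rising edge with $\gamma>0$, the formula becomes
\[
\bar V_{k,a_p}\simeq\mu_\lambda\,\omega^{k-1-A}\oplus\mu_{\lambda^{-1}}\,\omega^A,\qquad \lambda=\overline{\binom{b+A}{A}\binom nA^{-1}\frac{a_p}{p^A}}.
\]
Put $r=k-2$ and write $r=a+(p-1)n$. Then $n\equiv a-r$ and $b\equiv a+1-2A$ modulo $p$. For $A=1$ and $A=2$, when $\binom nA$ is a unit, we get respectively
\[
\lambda=\overline{\frac{a}{a-r}\cdot\frac{a_p}{p}}\qquad\text{and}\qquad\lambda=\overline{\frac{(a-1)(a-2)}{(r-a)(r-a+1)}\cdot\frac{a_p}{p^2}}.
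\]
These are the constants found in slope $1$ by Bhattacharya--Ghate--Rozensztajn \cite{BGR} and in slope $2$ by Ghate--Majumder \cite{GM}, using the $p$-adic local Langlands correspondence.

\begin{thebibliography}{LTXZ}

\bibitem[Ars]{Ars} B. Arsovski, \emph{On the reductions of certain two-dimensional crystalline representations, II}, arXiv:1808.03224.

\bibitem[BL]{BL} J. Bergdall and B. Levin, \emph{Reductions of some two-dimensional crystalline representations via Kisin modules}, Int. Math. Res. Not. (2022).

\bibitem[BLZ]{BLZ} L. Berger, H. Li and H. J. Zhu, \emph{Construction of some families of $2$-dimensional crystalline representations}, Math. Ann. 329 (2004).

\bibitem[BGR]{BGR} S. Bhattacharya, E. Ghate and S. Rozensztajn, \emph{Reductions of Galois representations of slope $1$}, J. Algebra 508 (2018).

\bibitem[BGV]{BGV} S. Bhattacharya, E. Ghate and R. Vangala, \emph{Reductions of crystalline representations of fractional slope $<p-1$}, arXiv:2607.00930.

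\bibitem[Dou]{Dou} G. Dousmanis, \emph{On reductions of families of crystalline Galois representations}, Doc. Math. 15 (2010).

\bibitem[FL]{FL} J.-M. Fontaine and G. Laffaille, \emph{Construction de repr\'esentations $p$-adiques}, Ann. Sci. \'Ecole Norm. Sup. 15 (1982).

\bibitem[GLS]{GLS} T. Gee, T. Liu and D. Savitt, \emph{The Buzzard--Diamond--Jarvis conjecture for unitary groups}, J. Amer. Math. Soc. 27 (2014).

\bibitem[Gha]{Gha} E. Ghate, \emph{Zig-zag for Galois representations}, arXiv:2211.12114.

\bibitem[GM]{GM} E. Ghate and S. Majumder, \emph{Reductions of Galois representations of slope $2$}, arXiv:2610.19293.

\bibitem[GP]{GP} E. Ghate and S. Pandey, \emph{Reductions of $\mathrm{GL}_2(\Q_{p^f})$-Banach spaces of slopes in $(0,1)$}, arXiv:2605.02654.

\bibitem[Gou]{Gou} F. Gouv\^ea, \emph{Where the slopes are}, J. Ramanujan Math. Soc. 16 (2001).

\bibitem[Guz1]{Guz1} A. Guzman, \emph{Reductions of some crystalline representations in the unramified setting}, arXiv:2410.00729.

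\bibitem[Guz2]{Guz2} A. Guzman, \emph{Reductions of crystalline representations for small weights}, arXiv:2410.01563.

\bibitem[Ked]{Ked} K. Kedlaya, \emph{Slope filtrations revisited}, Doc. Math. 10 (2005).

\bibitem[Kis]{Kis} M. Kisin, \emph{Crystalline representations and $F$-crystals}, in Algebraic geometry and number theory, Progr. Math. 253 (2006).

\bibitem[Laf]{Laf} G. Laffaille, \emph{Groupes $p$-divisibles et modules filtr\'es: le cas peu ramifi\'e}, Bull. Soc. Math. France 108 (1980).

\bibitem[LTXZ]{LTXZ} R. Liu, N. X. Truong, L. Xiao and B. Zhao, \emph{Slopes of modular forms and geometry of eigencurves}, arXiv:2302.07697.

\bibitem[Ses]{Ses} C. S. Seshadri, \emph{Triviality of vector bundles over the affine space $K^2$}, Proc. Nat. Acad. Sci. USA 44 (1958).

\bibitem[Wan]{Wan} L. Wang, \emph{The local and global ghost theorems in the non-generic case}, arXiv:2609.16714.

\bibitem[Yas]{Yas} S. Yasuda, \emph{Construction of two-dimensional $p$-adic representations with integral coefficients} (in Japanese; a report on joint work with G. Yamashita), Proceedings of the 57th Algebra Symposium, Math. Soc. Japan (2012).

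\end{thebibliography}

\end{document}
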